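\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\let\germ=\mathfrak
\let\eps=\varepsilon
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\numberwithin{equation}{section}
\title[Minimal decay in infinite volume]
{Minimal decay in infinite volume and rigidity of the bottom of the spectrum in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a simple group of rank at least two over a local field of characteristic zero. Among all nonsingular actions of $G$ without finite invariant measure, the slowest decay of matrix coefficients is shown to occur on algebraic homogeneous spaces. For split $G$, every rate of decay is shown to come from a Levi subgroup, with a continuous parameter only on its factors of rank one. This applies to $L^2(G/\Gamma)$ for every discrete subgroup $\Gamma$. It gives the sharp spectral gap for infinite-volume locally symmetric spaces of split real and complex groups.
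\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\mathbb F$ is a local field of characteristic zero, and $\mathbb F_0$ (that is, $\mathbb R$ or $\mathbb Q_p$) is the closure of $\mathbb Q$ in it. The group $G$ consists of the $\mathbb F$-points of a simply connected, absolutely almost simple group $\mathbf G$ of $\mathbb F$-rank at least two. We choose a maximal compact subgroup $K$, special if $\mathbb F$ is $p$-adic. The relative root system is $\Phi$, its Weyl group is $W$, and $\rho$ is half the sum of the positive roots with multiplicities. The spherical functions $\varphi_\nu$ are normalized so that $\varphi_\rho=1$.

A {\it $G$-space} is a standard $\sigma$-finite measure space $X$ with a measurable action of $G$ which preserves the measure class. It carries the unitary representation $\pi_X$ on $L^2(X)$. We call $X$ {\it infinite} if it has no absolutely continuous invariant probability measure. The main example is $G/\Gamma$, where $\Gamma$ is discrete and not a lattice.

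\begin{definition}
For a $G$-space $X$ put
$$
\Xi_X(g)=\sup|(\pi_X(g)v,v')|,
$$
the supremum being over $K$-fixed unit vectors. The minimal decay of $G$ in infinite volume, $p_\infty(G)$, is the infimum of the numbers $p$ such that the $K$-finite matrix coefficients of $\pi_X$ lie in $L^p(G)$ for every infinite $G$-space $X$.
\end{definition}

The same infimum over all unitary representations without fixed vectors is the minimal decay $p(G)$. It was studied in \cite{Li,LiZhu,Oh}. For several exceptional groups, Loke and Savin \cite{LS} and Salmasian \cite{Sal} showed that it is attained by the minimal representation; for split $\mathbf E_6,\mathbf E_7,\mathbf E_8$ the values are $8,9,\frac{29}3$. A principal use of such bounds is to prove that discrete subgroups of infinite covolume have a spectral gap and grow strictly more slowly than lattices. This is due to Corlette \cite{Cor} in rank one, and to Leuzinger \cite{Leu} and Quint \cite{Quint} in higher rank. Their arguments treat $L^2(G/\Gamma)$ as an arbitrary unitary representation. They leave open how large the gap really is, and which rates of decay can occur.

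By an {\it algebraic subgroup} of $G$ we mean the group of $\mathbb F_0$-points of an algebraic subgroup of $\mathrm{Res}_{\mathbb F/\mathbb F_0}\mathbf G$. If $H$ is a proper one, then $G/H$ is infinite by the Borel density theorem. The following bound is therefore optimal.

\begin{theorem}\label{general}
For every infinite $G$-space $X$ and every $g\in G$,
$$
\Xi_X(g)\leq\sup_H\Xi_{G/H}(g),
$$
where $H$ runs over the proper algebraic subgroups of $G$.
\end{theorem}

Now suppose that $\mathbf G$ is split; this includes all complex groups. A {\it Levi subsystem} is the intersection $\Psi$ of $\Phi$ with a linear subspace. Let $\Psi_1,\dots,\Psi_r$ be its irreducible components, and let $\rho_{\Psi_i}$ be half the sum of the positive roots in $\Psi_i$. A {\it Levi exponent} is a dominant linear form which is $W$-conjugate to
\begin{equation}\label{levi}
t_1\rho_{\Psi_1}+\cdots+t_r\rho_{\Psi_r},\qquad
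0<t_i\leq1,\quad t_i=1\ \text{ if }\ \mathrm{rank}\,\Psi_i\geq2 .
\end{equation}
The empty sum is allowed.

\begin{theorem}\label{main}
Let $\mathbf G$ be split.
\begin{enumerate}
\item[1.] For every $G$-space $X$, the function $\Xi_X$ is the maximum of the $\varphi_\nu$ over a compact set of Levi exponents. This set omits $\rho$ if $X$ is infinite.
\item[2.] For every discrete subgroup $\Gamma$ there is a Levi exponent $\nu_\Gamma$ with $\Xi_{G/\Gamma}=\varphi_{\nu_\Gamma}$. If $\mathbb F$ is archimedean, every Levi exponent with all $t_i=1$ is some $\nu_\Gamma$.
\item[3.] For the exceptional groups,
$$
\begin{array}{c|ccccc}
\mathbf G&\mathbf G_2&\mathbf F_4&\mathbf E_6&\mathbf E_7&\mathbf E_8\\ \hline
p_\infty(G)&3&4&11/2&17/3&29/6
\end{array}
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\mathbf G$ be split and $\Gamma$ discrete. For compact $\Omega\subset G$ and dominant $a$ in the split torus,
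$$
\#(\Gamma\cap\Omega a\Omega)\ll_{\Gamma,\Omega,\eps}a^{\rho+\nu_\Gamma+\eps\rho}.
$$
If $\mathbb F$ is archimedean, the bottom of the spectrum of the Laplacian on $\Gamma\backslash G/K$ is $|\rho|^2-|\nu_\Gamma|^2$. Its least value over all $\Gamma$ of infinite covolume is
$|\rho|^2-\max_{\Psi}|\rho_\Psi|^2$, where $\Psi$ runs over the proper Levi subsystems.
\end{corollary}

\noindent{\bf Remarks.}\\
\noindent 1. No finite generation, Zariski density or geometric finiteness is assumed. For split real $\mathbf E_8$, with roots of squared length $2$, the sharp gap in Corollary \ref{cor} is $841/2$. The minimal representation has eigenvalue $240$, so no estimate valid for all nontrivial irreducible unitary representations can give more than that.\\

\noindent 2. Theorem \ref{main} says something even where the known gap is sharp. For $SL_4$, either $\nu_\Gamma$ is $\rho$ or $(1,0,0,-1)$, or all its coordinates are at most $\frac12$. The complementary series joining $(\frac12,\frac12,-\frac12,-\frac12)$ to $(1,0,0,-1)$ never gives the bottom of the spectrum.\\

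\noindent 3. The closest earlier work is by Fraczyk and Lee \cite{FL} and by Edwards, Fraczyk, Lee and Oh \cite{EFLO}. They show that for a Zariski dense $\Gamma$ of infinite covolume, the Bowen--Margulis--Sullivan measure is infinite and the bottom of the spectrum is not an $L^2$ eigenvalue. The idea of applying the high entropy method of Einsiedler and Katok \cite{EK} to such a measure is theirs. Here we pass to a limit space on which the bottom is {\it always} an eigenvalue. Singular exponents and parabolic subgroups then appear, and we classify the outcomes. For the relation between growth and the joint spectrum see \cite{LWW}, and for decay on algebraic homogeneous spaces see \cite{BK}.\\

\noindent 4. Theorem \ref{general} covers non-split groups, such as the two treated in \cite{Sal}, but we do not evaluate its right side for them.

\section{Leafwise measures}

This section collects what we need from the theory of measures invariant under a split torus. We do not assume that $\mathbf G$ is split.

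Let $S$ be a maximal split torus and $B\supset S$ a minimal parabolic subgroup with unipotent radical $N$, so that $G=KB$. Each $\lambda\in X^*(S)\otimes\mathbb R$ defines a positive character $b\mapsto b^\lambda$ of $B$, with $s^\alpha=|\alpha(s)|_{\mathbb F}$ for the normalized absolute value. Put $\varpi=\frac12$ or $\varpi=p$ according as $\mathbb F_0=\mathbb R$ or $\mathbb Q_p$, and let
$$
A=\{\chi(\varpi):\chi\in X_*(S)\}.
$$
Subspaces and subalgebras of $\germ g$ are taken over $\mathbb F_0$, and $\dim$ means $\dim_{\mathbb F_0}/[\mathbb F:\mathbb F_0]$.

Let $\Phi_0$ be the set of indivisible roots. For $\alpha\in\Phi_0$ let $V_\alpha=\exp(\germ g_\alpha+\germ g_{2\alpha})$. For an $A$-stable subspace $\germ v$ of its Lie algebra put
$$
D(\germ v)=\dim(\germ v\cap\germ g_\alpha)+2\dim(\germ v\cap\germ g_{2\alpha}).
$$
With $m_\alpha=D(\germ g_\alpha+\germ g_{2\alpha})$ we have $2\rho=\sum_{\alpha\in\Phi_0^+}m_\alpha\alpha$.

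Let $G$ act continuously on a compact metrizable space $Y$, and let $\theta$ be an $A$-invariant probability measure on $Y$. Fix a cocompact lattice $\Lambda\subset G$ \cite{BH}. It contains no nontrivial unipotent element, so unipotent subgroups act freely on $Y\times G/\Lambda$. By the leafwise measures of $\theta$ we mean those of $\theta\times\mathrm{Haar}$ on this product. We omit the second coordinate from the notation.

Let $V$ be a unipotent algebraic subgroup normalized by $A$. The leafwise measure $\theta^V_y$ is a Radon measure on $V$, defined up to a scalar for almost all $y$, whose support contains $1$ \cite[Section 6]{EL}. It describes the conditional measures on bounded plaques of the orbit $Vy$. On a conull set,
\begin{equation}\label{leaf}
\theta_y^V\propto\theta^V_{sy}\,s\quad(s\in V),\qquad
\theta^V_{ay}\propto a\,\theta^V_y\,a^{-1}\quad(a\in A).
\end{equation}
It is Haar measure if $\theta$ is $V$-invariant. It is a point mass if some conull set meets every $V$-orbit at most once.

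We will recognize leafwise measures as follows. Let $\varrho$ be a positive continuous probability density on $V$, let $(n,y)$ have law $\varrho(n)dn\,d\theta(y)$, and let $\kappa_z$ be the conditional law of $n$ given $ny=z$. Then for almost all $(n,y)$,
\begin{equation}\label{bayes}
\kappa_{ny}(nE^{-1})\asymp\theta^V_y(E)
\end{equation}
for Borel sets $E$ in a small neighborhood of $1$, with constants independent of $E$. Indeed, condition on the plaque of $y$, and write $y=sy_0$ with $y_0$ a base point of the plaque. Then $(r,s)=(ns,s)$ has law proportional to $\varrho(rs^{-1})\,dr\,d\theta^V_{y_0}(s)$, and $z$ determines $r$. An orbit contains only countably many plaques, so the extra conditioning merely restricts $\kappa_z$. The $G/\Lambda$-coordinate of $z$ is independent of $n$ and of the $Y$-coordinate, so it does not affect $\kappa_z$.

For $\alpha\in\Phi_0$, let $\germ s_\alpha=\germ s_\alpha(y)$ be the smallest $A$-stable subalgebra whose exponential supports $\theta_y^{V_\alpha}$. Let $\germ i_\alpha\subset\germ s_\alpha$ be the largest one whose exponential leaves $\theta_y^{V_\alpha}$ invariant. The next statement is from \cite[Theorems 8.4 and 8.5]{EK}, where the space need not be homogeneous. See also \cite[Sections 8 and 9]{EL}.

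\begin{proposition}[Einsiedler--Katok]\label{EK}
For almost all $y$ the following hold.
\begin{enumerate}
\item[1.] Let $V$ be the unipotent radical of a parabolic subgroup containing $S$. For a suitable ordering of the $V_\alpha\subset V$, the measure $\theta_y^V$ is proportional to the image of $\prod\theta_y^{V_\alpha}$ under multiplication.
\item[2.] If $\alpha,\beta\in\Phi_0$ and $\beta\neq\pm\alpha$, then
$[\germ s_\alpha,\germ s_\beta]\subset\bigoplus_{\delta\in\Phi_0}\germ i_\delta$.
\end{enumerate}
\end{proposition}

We also recall the standard entropy contributions of the root groups.

\begin{lemma}\label{dimension}
For almost all $y$ there are numbers $\gamma_\alpha=\gamma_\alpha(y)$, with
$$
D(\germ i_\alpha)\leq\gamma_\alpha\leq D(\germ s_\alpha),
$$
such that for every compact neighborhood $C$ of $1$ in $V_\alpha$ and every $a\in A$ with $a^\alpha>1$,
$$
\lim_{j\to\infty}-\tfrac1j\log\theta_y^{V_\alpha}(a^{-j}Ca^j)=\gamma_\alpha\log a^\alpha .
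$$
\end{lemma}

\begin{proof}
Put $C_j=a^{-j}Ca^j$. The group $A$ acts on $V_\alpha$ through one family of dilations, so it suffices to treat one $a$ and one $C$, with $C_1\subset C$. By (\ref{leaf}), the logarithm of $\theta_y^{V_\alpha}(C)/\theta_y^{V_\alpha}(C_j)$ is a Birkhoff sum of a nonnegative function. Hence the limit exists in $[0,\infty]$.

A bounded subset of $V_\alpha$ contains $\gg a^{jD(\germ i_\alpha)\alpha}$ disjoint translates of $C_j$ by elements of $\exp\germ i_\alpha$. This gives the lower bound.

A bounded part of $\exp\germ s_\alpha$ is covered by $\ll a^{jD(\germ s_\alpha)\alpha}$ right translates of $C_j$. By the Borel--Cantelli lemma,
$\theta^{V_\alpha}_y(C_js)\gg j^{-2}a^{-jD(\germ s_\alpha)\alpha}$ for $\theta_y^{V_\alpha}$-almost all $s$. The upper bound now follows from (\ref{leaf}), since $\germ s_\alpha(sy)=\germ s_\alpha(y)$ for almost all such $s$.
\end{proof}

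\section{Matrix coefficients}

For $g\in G$ choose $b(g)\in B$ with $g\in Kb(g)$. For real $\nu$, the Poisson kernel and the spherical function are
$$
P(g,kB)=b(g^{-1}k)^{-\rho-\nu},\qquad\varphi_\nu(g)=\int_KP(g,kB)\,dk .
$$
We have $P(gh,\xi)=P(g,\xi)P(h,g^{-1}\xi)$. The function $\nu\mapsto\varphi_\nu(g)$ is convex and $W$-invariant. For dominant $\nu$ and $a$, and a suitable $d$,
\begin{equation}\label{HC}
a^{\nu-\rho}\ll\varphi_\nu(a)\ll(1+\log a^\rho)^d\,a^{\nu-\rho}.
\end{equation}
Let $\mathcal H$ be the commutative algebra $L^1(K\backslash G/K)$, and put $\hat f(\nu)=\int_Gf\varphi_\nu$.

In the following classical statement, existence is in \cite{Fur} and \cite[Chapters XIII and XV]{GJT}. Uniqueness is the cyclicity of the spherical vector \cite{Kos,Kato}.

\begin{proposition}\label{poisson}
Every nonnegative spherical function is $\varphi_\nu$ for a unique real dominant $\nu$. For such a $\nu$, let $u\geq0$ be a continuous function on $G/K$ with
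\begin{equation}\label{mean}
\int_Ku(gkh)\,dk=u(g)\varphi_\nu(h)\qquad(g,h\in G).
\end{equation}
Then $u(g)=\int P(g,\xi)\,d\mu_u(\xi)$ for a unique finite positive measure $\mu_u$ on $G/B$.
\end{proposition}

\begin{definition}\label{exponent}
A real dominant $\nu$ is an exponent of the $G$-space $X$ if $\varphi_\nu$ is bounded and there are $K$-fixed unit vectors $v_j\geq0$ with
$\|\pi_X(f)v_j-\hat f(\nu)v_j\|\to0$ for all $f\in\mathcal H$. The set of exponents is denoted by $\Sigma(X)$.
\end{definition}

The set $\Sigma(X)$ is bounded by (\ref{HC}), and closed by a diagonal argument. If $\rho\in\Sigma(X)$, then $\pi_X$ weakly contains the trivial representation. By property $T$ it then has a fixed vector, so $X$ is not infinite.

\begin{proposition}\label{maximum}
Let $X$ be a $G$-space and $\pi=\pi_X$.
\begin{enumerate}
\item[1.] For $0\leq f\in\mathcal H$ we have $\|\pi(f)\|=\max_{\nu\in\Sigma(X)}\hat f(\nu)$. Moreover $\Xi_X=\max_{\nu\in\Sigma(X)}\varphi_\nu$.
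\item[2.] Every $K$-finite matrix coefficient of $\pi$ is $O(\Xi_X)$.
\item[3.] If $X=G/\Gamma$ with $\Gamma$ discrete, one exponent $\nu_\Gamma$ attains all the maxima in part 1.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Clearly $\hat f(\nu)\leq\|\pi(f)\|$ for every exponent $\nu$. Take an everywhere positive continuous $h\in\mathcal H$ of integral one, and put $F=f+\eps h$. On the $K$-fixed vectors, $\pi(\mathcal H)$ generates a separable commutative $C^*$-algebra. Choose a character $\chi$ of it with $|\chi(F)|=\|\pi(F)\|$, and unit approximate eigenvectors $z_j$ for $\chi$.

Let $f'\geq0$ be a continuous element of $\mathcal H$ with compact support. Then $F\geq cf'$ for some $c>0$. Put $d_j=\pi(f')|z_j|-|\pi(f')z_j|\geq0$. Since $\pi$ preserves positivity,
$$
|\pi(F)z_j|+c\,d_j\leq\pi(F)|z_j|.
$$
Hence $\|\pi(F)z_j\|^2+c^2\|d_j\|^2\leq\|\pi(F)\|^2$, and $d_j\to0$. So the $|z_j|$ are approximate eigenvectors of $\pi(f')$, with eigenvalue $|\chi(f')|$.

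By linearity and density they are approximate eigenvectors for all of $\mathcal H$. The eigenvalues form a positive character, whose value at $F$ is $\|\pi(F)\|$. By Proposition \ref{poisson} this character comes from an exponent $\nu$, and $\hat f(\nu)\geq\|\pi(f)\|-\eps$. This proves the first formula. The second follows by letting $f$ approach the invariant probability measure on $KgK$.

2. If $v_1,\dots,v_m$ is an orthonormal basis of a $K$-stable subspace, then $(\sum|v_i|^2)^{1/2}$ is $K$-fixed and dominates each $|v_i|$.

3. Let $v$ be the characteristic function of a $K$-stable compact neighborhood of the base point. Every bounded function of compact support is dominated by $\pi(f')v$ for some $0\leq f'\in\mathcal H$. Let $T=\pi(f^**f)$ with $f\geq0$. As $T$ preserves positivity and commutes with $\pi(f')$, the spectral theorem gives
$\|T\|=\lim(T^jv,v)^{1/j}$.

If $f'$ is large on a large compact set, then $\pi(f')v'\geq(v',v)v$ for all $v'\geq0$. So for two operators $T_1,T_2$ of the above form,
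$$
(T_1^j\pi(f')T_2^jv,v)\geq(T_1^jv,v)(T_2^jv,v).
$$
Therefore $\|T_1T_2\|=\|T_1\|\,\|T_2\|$. It follows that an exponent which is maximal for a finite product is maximal for each factor. Compactness of $\Sigma(X)$ finishes the proof.
\end{proof}

\section{Random eigenfunctions}

In this section we express an exponent through the numbers $\gamma_\alpha$. Fix a $G$-space $X$ and $\nu\in\Sigma(X)$.

Let $Y$ be the set of solutions $u\geq0$ of (\ref{mean}) with $u(1)=1$. By Proposition \ref{poisson}, $u\mapsto\mu_u$ identifies $Y$ with the compact space of probability measures on $G/B$. In particular each $u\in Y$ is strictly positive. The group $G$ acts on $Y$ by
$$
(gu)(h)=u(g^{-1}h)/u(g^{-1}),
$$
and the uniqueness of $\mu_u$ gives
\begin{equation}\label{conformal}
g_*\mu_u=u(g^{-1})\,P(g,\cdot)\,\mu_{gu}.
\end{equation}

\begin{proposition}\label{formula}
There is an $A$-invariant probability measure $\theta$ on $Y$ such that, almost everywhere,
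\begin{equation}\label{key}
2(\rho+\nu)=\sum_{\alpha\in\Phi_0^+}(\gamma_\alpha+\gamma_{-\alpha})\,\alpha ,
\end{equation}
and $\gamma_\alpha+\gamma_{-\alpha}=m_\alpha$ whenever $(\nu,\alpha)=0$.
\end{proposition}

The proof needs two lemmas. The first replaces $X$ by a space on which $\nu$ is a true eigenvalue.

\begin{lemma}\label{limit}
There is a probability measure $\tau$ on $Y$ with $g_*\tau=u(g)^2\,\tau$ for all $g\in G$.
\end{lemma}

\begin{proof}
Let $v_j$ be as in Definition \ref{exponent}. Adding a small vector, we may assume $v_j>0$ almost everywhere. Fix a continuous $f_0\geq0$ in $\mathcal H$ with compact support and $\hat f_0(\nu)=1$. Put $v_j'=\pi(f_0)v_j$, so that $\|v_j'-v_j\|\to0$. For almost all $x\in X$,
$$
u_x(g)=\frac{(\pi(g)v_j')(x)}{v_j'(x)}
=\int_Gf_0(g^{-1}h)\,\frac{(\pi(h)v_j)(x)}{v_j'(x)}\,dh
$$
defines a positive continuous function on $G/K$. For each $g$ we have $u_{gx}=gu_x$ almost everywhere.

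Let $\mathcal U$ be the Polish space of continuous functions $u\geq0$ on $G/K$ with $u(1)=1$. Let $\tau_j$ be the law of $u_x\in\mathcal U$ when $x$ has density $(v_j')^2/\|v_j'\|^2$. Translation by $g$ takes the density $(v_j')^2$ to $(\pi(g)v_j')^2$. Hence
\begin{equation}\label{change}
\int F(gu)\,d\tau_j(u)=\int F(u)\,u(g)^2\,d\tau_j(u).
\end{equation}

By the Cauchy--Schwarz inequality, the fraction under the integral sign defining $u_x$ has expectation at most $\|v_j'\|^{-1}$ for each $h$. As $f_0$ is uniformly continuous, Markov's inequality and the Arzel\`a--Ascoli theorem show that the $\tau_j$ are tight. Let $\tau$ be a limit point. For $f\in\mathcal H$ of compact support,
$$
\int\Big|\int_Gu(gh)f(h)\,dh-\hat f(\nu)u(g)\Big|^2d\tau_j(u)
=\frac{\|\pi(f)v_j'-\hat f(\nu)v_j'\|^2}{\|v_j'\|^2}\to0 .
$$
So $\tau$ is carried by $Y$.

Finally, let $F$ be bounded and continuous, and zero unless $c^{-1}\leq u(g)\leq c$. Both integrands in (\ref{change}) then extend to bounded continuous functions on $\mathcal U$, so (\ref{change}) passes to the limit. On $Y$ the value $u(g)$ stays between two positive constants, so these $F$ suffice.
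\end{proof}

Now choose $u$ according to $\tau$, and then two independent points $\xi,\eta\in G/B$ according to $\mu_u$. Let $\mathbf T$ be the law of $(u,\xi,\eta)$, and $\sigma$ the law of $(\xi,\eta)$. Since $u(g^{-1})=(gu)(g)^{-1}$, the two factors $u(g^{-1})$ from (\ref{conformal}) cancel the density in Lemma \ref{limit}. Thus
\begin{equation}\label{twopoint}
g_*\mathbf T=P(g,\xi)P(g,\eta)\,\mathbf T .
\end{equation}
The essential point is that this density does not depend on $u$.

Let $MU\supset B$ be the parabolic subgroup whose Levi factor $M$ has the roots orthogonal to $\nu$. Let $\bar U$ be the opposite of $U$, and $2\rho_U$ the sum of the roots of $U$ with multiplicities. Let $\xi_0,\eta_0\in G/B$ be the points with stabilizers $B$ and $(B\cap M)\bar U$.

\begin{lemma}\label{orbit}
The measure $\sigma$ is carried by the $G$-orbit of $(\xi_0,\eta_0)$. Given $\xi=\xi_0$, we have $\eta=n\eta_0$, where $n\in U$ has a positive continuous density. The same holds with $\xi,\xi_0,U$ and $\eta,\eta_0,\bar U$ interchanged. Moreover,
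\begin{equation}\label{character}
P(a,\eta_0)\,P(a^{-1},\xi_0)=a^{-2\rho_U-2\nu}\qquad(a\in A).
\end{equation}
\end{lemma}

\begin{proof}
By $K$-invariance, $\sigma=\int_Kk_*(\delta_{\xi_0}\times\sigma_1)\,dk$ for a $(K\cap B)$-invariant probability measure $\sigma_1$. The translate by $g$ of the $K$-invariant measure on $G/B$ has density $b(g^{-1}k)^{-2\rho}$. So (\ref{twopoint}) gives
\begin{equation}\label{sigmaone}
b_*\sigma_1=b^{\nu-\rho}P(b,\cdot)\,\sigma_1\qquad(b\in B).
\end{equation}

Suppose that $\sigma_1$ charges the Bruhat cell of $w\in W$, with $w$ represented in $K$. The group $N_w=N\cap w\bar Nw^{-1}$ acts simply transitively on this cell. By (\ref{sigmaone}) for $b\in N_w$, the restriction of $\sigma_1$ to the cell is a multiple of $P(n^{-1},wB)\,dn$.

The roots of $N_w$ add up to $\rho-w\rho$, and $P(a,wB)=a^{w(\rho+\nu)}$. Comparing the densities at $n=1$ in (\ref{sigmaone}) for $b=a$, we get $w\nu=-\nu$. By the Gindikin--Karpelevich formula, $\int_{N_w}P(n^{-1},wB)\,dn$ is finite only if $(-w\nu,\alpha)>0$ for every root $\alpha$ of $N_w$. Hence $N_w\subset U$.

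Conversely, $(\nu,\alpha)>0$ implies $(\nu,w^{-1}\alpha)<0$, so $\alpha$ is a root of $N_w$. Thus $N_w=U$ and $wB=\eta_0$. This proves the first two assertions and (\ref{character}). Since $\sigma$ is symmetric, $w^2=1$ in $W$. As $wUw^{-1}=\bar U$, translation by $w$ gives the third.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
Let $\theta_{\xi,\eta}$ be the conditional law of $u$ given $(\xi,\eta)$. By (\ref{twopoint}), for each $g$ we have $\theta_{g\xi,g\eta}=g_*\theta_{\xi,\eta}$ almost everywhere. As $\sigma$ lives on one orbit, we may arrange that this holds everywhere on the orbit. Put $\theta=\theta_{\xi_0,\eta_0}$. It is invariant under the stabilizer $B\cap M$, which contains $A$.

Condition $\mathbf T$ on $\xi=\xi_0$; this is meaningful by $K$-invariance. Then $(u,\eta)=(ny,n\eta_0)$, where $n$ is as in Lemma \ref{orbit} and $y$ is independent of $n$, with law $\theta$. The law of $\eta$ given $u$ is still $\mu_u$. From (\ref{bayes}), (\ref{conformal}) and symmetry, for $\theta$-almost all $u$ and small sets $E$,
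\begin{equation}\label{identify}
\theta_u^U(E)\asymp\mu_u(E^{-1}\eta_0),\qquad
\theta_u^{\bar U}(E)\asymp\mu_u(E^{-1}\xi_0).
\end{equation}
The same description shows that the $U$-invariant set
$$
Y_0=\{u:\mu_u(U\eta_0)=1\}
$$
has full $\theta$-measure.

First let $\alpha\in\Phi_0^+$ be orthogonal to $\nu$. Then $V_\alpha\subset B\cap M$, so $\gamma_\alpha=m_\alpha$. For $1\neq s\in V_{-\alpha}$, the set $sU\eta_0=Us\eta_0$ is disjoint from $U\eta_0$, because the stabilizer of $\eta_0$ in $MU$ is $B\cap M$. Hence $sY_0\cap Y_0=\emptyset$, and $\gamma_{-\alpha}=0$. This proves the last assertion of the proposition.

Next take a strictly dominant $a\in A$, and compact neighborhoods $C\subset U$ and $\bar C\subset\bar U$ of $1$. For $n\in C$ and $j\geq0$ the elements $a^{-j}na^j$ stay bounded, so $P(a^j,n\eta_0)\asymp P(a^j,\eta_0)$. The same holds on the opposite side. By (\ref{conformal}),
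\begin{align*}
\mu_u(a^{-j}Ca^j\eta_0)&\asymp u(a^{-j})\,P(a^j,\eta_0)\,\mu_{a^ju}(C\eta_0),\\
\mu_u(a^{j}\bar Ca^{-j}\xi_0)&\asymp u(a^{j})\,P(a^{-j},\xi_0)\,\mu_{a^{-j}u}(\bar C\xi_0).
\end{align*}
Multiply these two relations, apply $-\frac1j\log$, and let $j\to\infty$.

By (\ref{identify}), Proposition \ref{EK}(1) and Lemma \ref{dimension}, the left side tends almost everywhere to
$$
\sum_{V_\alpha\subset U}(\gamma_\alpha+\gamma_{-\alpha})\log a^\alpha .
$$
On the right side, the last factors are almost surely positive by (\ref{identify}), and their laws do not depend on $j$. So their contribution tends to zero in probability. With the continuous function $\ell(u)=\log u(a)$ we have
$$
\log\big(u(a^j)u(a^{-j})\big)=\sum_{i=0}^{j-1}\ell(a^{-i}u)-\sum_{i=1}^{j}\ell(a^iu).
$$
This is $o(j)$ almost everywhere, because forward and backward ergodic averages agree. Only (\ref{character}) remains. The strictly dominant elements generate $A$, so
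$$
\sum_{V_\alpha\subset U}(\gamma_\alpha+\gamma_{-\alpha})\,\alpha=2\rho_U+2\nu .
$$
Adding the positive roots of $M$ gives (\ref{key}).
\end{proof}

\section{Classification of exponents}

Keep $\nu$ and $\theta$ as in section 4. Fix one point at which the conclusions of Proposition \ref{EK}, Lemma \ref{dimension} and Proposition \ref{formula} all hold. The rest of this section is algebraic.

\begin{proposition}\label{subalgebra}
If $\nu\neq\rho$, there is a proper $A$-stable subalgebra $\germ h\subset\germ g$ such that
\begin{equation}\label{hbound}
2(\rho+\nu)\leq\sum_{\alpha\in\Phi^+}\dim\big(\germ h\cap(\germ g_\alpha+\germ g_{-\alpha})\big)\,\alpha
\end{equation}
on the dominant chamber.
\end{proposition}

\begin{proof}
Let $\germ l_\alpha$ be the subalgebra generated by $\germ s_\alpha$ and $\germ s_{-\alpha}$. Iterating Proposition \ref{EK}(2) gives
\begin{equation}\label{iterate}
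[\germ l_\alpha,\germ s_\beta]\subset\bigoplus_{\delta\neq\pm\alpha}\germ i_\delta
\qquad(\beta\neq\pm\alpha).
\end{equation}
So $\germ h=\sum\germ l_\alpha$ is stable under every $\mathrm{ad}\,\germ s_\beta$, and is a subalgebra. Since $\gamma_\alpha\leq D(\germ s_\alpha)$, (\ref{hbound}) follows from (\ref{key}).

Suppose $\germ h=\germ g$. Comparing weights, $\germ l_\alpha$ contains every root space whose root is proportional to $\alpha$. In particular no $\germ s_\alpha$ is zero.

Let $\delta\in\Phi$. As $\Phi$ is irreducible of rank at least two, some $\beta\in\Phi_0$ not proportional to $\delta$ has $(\delta,\beta)>0$. Take a nonzero $x\in\germ s_\beta$ of weight $\beta'\in\{\beta,2\beta\}$. It lies in an $\germ{sl}_2$-triple whose neutral element is the coroot of $\beta'$. Therefore $\germ g_\delta=[\germ g_{\delta-\beta'},x]$, and by (\ref{iterate}) this lies in the sum of the $\germ i_\alpha$. Hence $\gamma_\alpha=m_\alpha$ for all $\alpha$, and (\ref{key}) gives $\nu=\rho$.
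\end{proof}

\begin{proposition}\label{classification}
If $\mathbf G$ is split, then $\nu$ is a Levi exponent.
\end{proposition}

\begin{proof}
Now $0\leq\gamma_\alpha\leq1$. Put
$$
c_\alpha=\gamma_\alpha+\gamma_{-\alpha}-1,\qquad\Psi=\{\alpha\in\Phi:c_\alpha>0\}.
$$
Proposition \ref{formula} says that $2\nu=\sum_{\alpha>0}c_\alpha\alpha$, and that $(\nu,\beta)>0$ for every $\beta\in\Psi^+=\Psi\cap\Phi^+$. Identify each root space with $\mathbb F$ by a Chevalley basis. The structure constants are nonzero integers, so
\begin{equation}\label{product}
\germ s_\alpha\germ s_\beta\subset\germ i_{\alpha+\beta}\qquad\text{if }\alpha+\beta\in\Phi .
\end{equation}
We first prove the following statement.

\begin{itemize}
\item[$\Diamond$] If $\beta\in\Psi$ and $\alpha,\alpha+\beta\in\Phi$, then $\gamma_\alpha=\gamma_{\alpha+\beta}\in\{0,1\}$.
\end{itemize}

Both $\germ s_\beta$ and $\germ s_{-\beta}$ are nonzero, so (\ref{product}) gives
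$$
\dim\germ s_\alpha\leq\dim\germ i_{\alpha+\beta}\leq\dim\germ s_{\alpha+\beta}\leq\dim\germ i_\alpha\leq\dim\germ s_\alpha .
$$
Thus $\gamma_\alpha=\gamma_{\alpha+\beta}=\dim\germ s_\alpha$. The set $\{x\in\mathbb F:x\germ s_\alpha\subset\germ s_\alpha\}$ is a subfield containing $\germ s_\beta\germ s_{-\beta}$. One of $\germ s_{\pm\beta}$ has dimension greater than $\frac12$, so this subfield is $\mathbb F$. Hence $\germ s_\alpha$ is $0$ or $\mathbb F$, which proves $\Diamond$.

Let $\beta\in\Psi$. By $\Diamond$, the function $c$ is invariant under the reflection $s_\beta$. Also $c_\alpha\in\{-1,0,1\}$ for each $\alpha\neq\pm\beta$ which is not orthogonal to $\beta$. So $\Psi$ is a root subsystem, and $c=1$ on its components of rank at least two. Write
$$
\nu=\nu_\Psi-\omega,\qquad
\nu_\Psi=\frac12\sum_{\alpha\in\Psi^+}c_\alpha\alpha,\qquad
\omega=\frac12\sum_{\alpha\in\Phi^+\setminus\Psi}|c_\alpha|\,\alpha .
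$$
Then $\nu_\Psi$ has the shape (\ref{levi}). It remains to show that $\omega=0$ and that $\Psi$ is a Levi subsystem.

Let $\beta$ be a simple root of $\Psi^+$, so that $\langle\nu_\Psi,\beta^\vee\rangle=c_\beta\leq1$. In $\langle\omega,\beta^\vee\rangle$, the terms with $s_\beta\alpha>0$ cancel under $\alpha\mapsto s_\beta\alpha$. The remaining $\alpha$ have $\langle\alpha,\beta^\vee\rangle\geq1$ and $|c_\alpha|\in\{0,1\}$. The involution $\alpha\mapsto-s_\beta\alpha$ permutes them without fixed points, and preserves both of these numbers. So $\langle\omega,\beta^\vee\rangle$ is a nonnegative integer.

Since $\langle\nu,\beta^\vee\rangle>0$, this integer is zero. Thus $\omega$ is orthogonal to $\Psi$, and $(\nu,\omega)=-|\omega|^2$. But $\nu$ is dominant and $\omega$ is a nonnegative combination of positive roots. Hence $\omega=0$, and $c$ vanishes outside $\Psi$.

Finally, let $\Psi'$ be the set of roots outside $\Psi$ in the linear span of $\Psi$. None of them is orthogonal to $\Psi$. By $\Diamond$ and the vanishing of $c$, the set $\Psi'$ is the disjoint union of $R=\{\alpha\in\Psi':\gamma_\alpha=1\}$ and $-R$.

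Suppose $\alpha,\alpha'\in R$ and $\alpha+\alpha'\in\Phi$. Then $\gamma_{\alpha+\alpha'}=1$ by (\ref{product}). If $\alpha+\alpha'$ were in $\Psi$, then $\Diamond$ would give $\gamma_{-\alpha'}=\gamma_\alpha=1$, which is false. So $\alpha+\alpha'\in R$.

A closed set of roots which is disjoint from its negative lies in a positive system \cite[VI.1.7]{Bou}. On the other hand $R$ is stable under the Weyl group of $\Psi$ and lies in the span of $\Psi$, so its elements add up to zero. Therefore $R$ is empty.
\end{proof}

\section{Decay on homogeneous spaces}

The next lemma rests on the computation near a fixed point used in \cite{BK}.

\begin{lemma}\label{lower}
Let $H\supset A$ be a closed subgroup whose Lie algebra satisfies (\ref{hbound}) for a dominant $\nu$. Then $\varphi_\nu\leq\Xi_{G/H}$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_{G/H}$, and let $\germ q$ be an $A$-stable complement to the Lie algebra of $H$. The exponential map identifies a small box $C\subset\germ q$ with a neighborhood of the base point, and $A$ acts linearly in this chart. Put $q_\alpha=\dim(\germ q\cap(\germ g_\alpha+\germ g_{-\alpha}))$. For dominant $a\in A$,
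$$
(\pi(a)1_C,1_C)\gg\frac{\mathrm{vol}(C\cap aC)}{\mathrm{vol}(aC)^{1/2}}
\asymp\prod_{\alpha\in\Phi^+}a^{-q_\alpha\alpha/2}\geq a^{\nu-\rho}.
$$

There is a compact set $\Omega$ such that every element of $G$ lies in $\Omega a\Omega$ for some dominant $a\in A$. Let $v$ be the characteristic function of a large $K$-stable compact subset of $G/H$. For $0\leq f\in\mathcal H$ of compact support, (\ref{HC}) gives
$$
\hat f(\nu)^j=\int_Gf^{*j}\varphi_\nu\ll j^d\,(\pi(f)^jv,v).
$$
So $\hat f(\nu)\leq\|\pi(f)\|$. Now apply Proposition \ref{maximum}(1) to $G/H$.
\end{proof}

\begin{lemma}\label{examples}
Let $\mathbf G$ be split, and let $Q=LN_Q$ be a parabolic subgroup whose Levi factor has root system $\Psi$. Then $\Xi_{G/Q}=\varphi_{\rho_\Psi}$. If $\mathbb F$ is archimedean, the same function is $\Xi_{G/\Gamma}$ for a discrete subgroup $\Gamma\subset Q$.
\end{lemma}

\begin{proof}
The $K$-fixed vectors of $\pi_{G/Q}$ form a line, whose spherical function is $\varphi_{\rho_\Psi}$.

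Let $\Gamma$ be the group of points of $Q'=[L,L]N_Q$ over $\mathbb Z$ or $\mathbb Z[i]$. It is a lattice in $Q'$, so $\pi_{G/\Gamma}$ contains $\pi_{G/Q'}$. The latter weakly contains $\pi_{G/Q}$, because $Q/Q'$ is abelian. Hence $\Xi_{G/\Gamma}\geq\Xi_{G/Q}$. For the reverse inequality, take $L^2$ norms along the fibers of $G/\Gamma\to G/Q$ and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Minimal decay and the spectral gap}

We can now prove the results of section 1.

\begin{proof}[Proof of Theorem \ref{general}]
Let $\nu\in\Sigma(X)$. Since $X$ is infinite, $\nu\neq\rho$, and Proposition \ref{subalgebra} provides a subalgebra $\germ h$. It is nonzero by (\ref{hbound}), and $\germ g$ is simple over $\mathbb F_0$. So its normalizer $H$ is a proper algebraic subgroup. It contains $A$, and its Lie algebra contains $\germ h$. Lemma \ref{lower} gives $\varphi_\nu\leq\Xi_{G/H}$, and Proposition \ref{maximum}(1) finishes the proof.
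\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts 1 and 2 follow from Propositions \ref{maximum} and \ref{classification} and Lemma \ref{examples}.

For part 3, the form (\ref{levi}) lies in the convex hull of $W\rho_\Psi$. So for infinite $X$,
\begin{equation}\label{final}
\Xi_X\leq\max_{\Psi\neq\Phi}\varphi_{\rho_\Psi},
\end{equation}
and each function on the right is $\Xi_{G/Q}$ for a proper parabolic subgroup $Q$.

Let $\nu$ be the dominant conjugate of $\rho_\Psi$. Let $r_i$ and $n_i$ be the coordinates of $2\rho$ and $2\nu$ in the simple roots, numbered as in \cite{Bou}. By (\ref{HC}), $\varphi_\nu\in L^{p+\eps}(G)$ for all $\eps>0$ exactly when
\begin{equation}\label{pvalue}
p\geq\max_i\frac{2r_i}{r_i-n_i}.
\end{equation}

The form $2\nu$ is the neutral element of a nilpotent element of the dual Lie algebra which is principal in a Levi subalgebra. The number $n_i+1$ is its order of nilpotency on the $i$-th fundamental representation. Hence $n_i$ cannot increase on passing to the closure of the orbit. By the tables in \cite[Sections 13.1 and 13.4]{Carter}, only the following $\Psi$ need be considered.

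\begin{enumerate}
\item[$\bullet\ \mathbf G_2$:] $2\rho=(10,6)$. The long and short $\mathbf A_1$ give $2\nu=(3,2)$ and $(2,1)$. The largest value in (\ref{pvalue}) is $3$.
\item[$\bullet\ \mathbf F_4$:] $2\rho=(16,30,42,22)$. The subsystems $\mathbf B_3$ and $\mathbf C_3$ give $(8,14,19,10)$ and $(6,12,18,10)$. The largest value is $4$.
\item[$\bullet\ \mathbf E_6$:] $2\rho=(16,22,30,42,30,16)$. The subsystem $\mathbf D_5$ gives
$$(10,14,18,26,18,10).$$
The largest value is $11/2$.
\item[$\bullet\ \mathbf E_7$:] $2\rho=(34,49,66,96,75,52,27)$. The subsystems $\mathbf E_6$ and $\mathbf D_6$ give
$$(22,30,42,60,46,32,16),\qquad(18,25,34,49,39,28,15).$$
The largest value is $17/3$.
\item[$\bullet\ \mathbf E_8$:] $2\rho=(92,136,182,270,220,168,114,58)$. The subsystem $\mathbf E_7$ gives
$$(52,76,102,151,124,96,66,34).$$
The largest value is $29/6$.
\end{enumerate}

By Proposition \ref{maximum}(2), these are the values of $p_\infty(G)$.
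\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\Omega$ is a symmetric, bi-$K$-invariant neighborhood of $1$. Let $f$ be the characteristic function of $\Omega^2a\Omega^2$, and put $v(g\Gamma)=\#(g\Gamma\cap\Omega)$. Unfolding gives
$$
\#(\Gamma\cap\Omega a\Omega)\ll(\pi_{G/\Gamma}(f)v,v)\ll\hat f(\nu_\Gamma)\ll a^{2\rho}\varphi_{\nu_\Gamma}(a).
$$
The first assertion follows from (\ref{HC}).

In the archimedean case the heat kernel $h_t$ is a positive element of $\mathcal H$, with $\hat h_t(\nu)=e^{-t(|\rho|^2-|\nu|^2)}$. By Proposition \ref{maximum}, the heat operator on $\Gamma\backslash G/K$ has norm $\hat h_t(\nu_\Gamma)$. This gives the bottom of the spectrum. If $\Gamma$ is not a lattice, then $|\nu_\Gamma|\leq|\rho_\Psi|$ for a proper Levi subsystem $\Psi$, by (\ref{levi}). By Lemma \ref{examples}, equality occurs for each $\Psi$.
\end{proof}

\end{document}
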